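\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\jac}{\operatorname{jac}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\epsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\abs}[1]{\left|#1\right|}

\title{Local Lyapunov Spectrum Rigidity without Hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

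\begin{document}
\maketitle

\begin{abstract}
Let $L$ be an irreducible ergodic automorphism of a torus. We show that if a smooth, $C^r$-small perturbation $f$ has the Lyapunov spectrum of $L$ on a set of positive volume, then $f$ is $C^\infty$ conjugate to $L$. The automorphism may have any number of eigenvalues on the unit circle, and $f$ need not preserve a volume. The result is stable: if the two spectra differ by $\Delta$, then $f$ is conjugate to a map at distance $O(\Delta^\alpha)$ from $L$, where $\alpha<1/2$ is arbitrary and $r$ depends on $\alpha$. No other ergodic automorphism of a nilmanifold is rigid in the smooth category.
\end{abstract}

\section{Introduction}

Lyapunov exponents are among the simplest quantities that survive a smooth change of coordinates. For an automorphism $L$ of a torus or a nilmanifold, they are the logarithms of the moduli of the eigenvalues. One may ask whether these finitely many numbers single out $L$, up to smooth conjugacy, among all nearby diffeomorphisms.

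If $L$ is Anosov, then structural stability supplies a topological conjugacy between $L$ and its perturbation, and the question concerns the regularity of this conjugacy. For volume-preserving perturbations, positive answers were given by Saghin and Yang \cite{SY} for irreducible toral automorphisms with simple spectrum, by Gogolev, Kalinin, and Sadovskaya \cite{GKS} for a large class with double exponents, and by DeWitt \cite{DeW21} for irreducible nilmanifold automorphisms with simple sorted spectrum. These conjugacies are $C^{1+\text{H\"older}}$, and on tori they are $C^\infty$ by \cite{KSW}. See \cite{KS,Wan} for recent work on the parallel problem for periodic data, and \cite{BS} for random Anosov systems.

In this paper, we treat automorphisms that are ergodic but need not be Anosov. An automorphism with eigenvalues on the unit circle is not structurally stable. There is then no conjugacy whose regularity one could study, and a conjugacy has to be produced from the exponents.

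Recall that $L\in \operatorname{GL}(d,\Z)$ acts ergodically on $\T^d$ exactly when no eigenvalue is a root of unity. It is \emph{irreducible} if its characteristic polynomial is irreducible over $\Q$. Write $\chi_1\ge\cdots\ge\chi_d$ for the exponents of $L$, and $s_1\ge \cdots\ge s_d$ for the singular values of a matrix. We say that $f$ \emph{has the Lyapunov spectrum of $L$ at $x$} if $\frac1n\log s_j(D_xf^n)\to\chi_j$ as $n\to+\infty$ for each $j$.

\begin{thm}\label{thm:rigidity}
Suppose that $L$ is an irreducible ergodic automorphism of $\T^d$. There exist $r$ and a $C^r$ neighborhood $\mc U$ of $L$ with the following property. If $f\in\mc U$ is $C^\infty$ and has the Lyapunov spectrum of $L$ on a set of positive volume, then $f$ is $C^\infty$ conjugate to $L$.
\end{thm}

As far as we know, the only earlier result of this kind for non-hyperbolic ergodic toral automorphisms is \cite[Thm.~1.5]{GKS}, as improved in \cite{KSW}. It requires that every power of $L$ be irreducible, that exactly two eigenvalues lie on the unit circle, that all the others be real, and that $f$ preserve volume. Its proof rests on the dichotomy of Rodriguez Hertz \cite{RH} and on a theorem of Avila and Viana \cite{AV}, both of which use that the center is two-dimensional. The extension of \cite{RH} in \cite{AU} has the same restriction on the center. Theorem \ref{thm:rigidity} needs none of these four assumptions.

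Our proof also shows what happens when the spectra are close but not equal. Set
\begin{equation}\label{eq:Delta}
\Delta(f)=\inf_g\ \limsup_{n\to\infty}\ \max_{1\le j\le d}\abs{\frac1n\int \log s_j(D_xf^n)\,g(x)\,dx-\chi_j},
\end{equation}
where $g$ runs over all bounded probability densities on $\T^d$. This number is invariant under $C^1$ conjugacy. It vanishes under the hypothesis of Theorem \ref{thm:rigidity}, as one sees by taking for $g$ a normalized indicator function. If $f$ preserves a volume, then $\Delta(f)$ is at most the largest difference between an averaged volume exponent of $f$ and the corresponding exponent of $L$. Our main result is the following, which contains Theorem \ref{thm:rigidity}.

\begin{thm}\label{thm:stability}
Suppose that $L$ is an irreducible ergodic automorphism of $\T^d$, that $k\ge1$, and that $0<\alpha<1/2$. There exist $r$, $C$, and a $C^r$ neighborhood $\mc U$ of $L$ such that for every $f\in\mc U$ there is a $C^k$ diffeomorphism $h$ with $\|h-\Id\|_{C^k}\le C\|f-L\|_{C^r}^{1/2}$ and
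\[
\|h^{-1}\circ f\circ h-L\|_{C^k}\le C\,\Delta(f)^{\alpha}.
\]
If $f$ is $C^\infty$, then so is $h$.
\end{thm}

The statement is false for $\alpha>1/2$, already on $\T^2$; see Section \ref{sec:examples}. We also determine the reach of Theorem \ref{thm:rigidity} within the class of nilmanifolds.

\begin{defn}
An automorphism $L$ of a nilmanifold is \emph{smoothly Lyapunov spectrum rigid} if it has a $C^\infty$ neighborhood in which every volume-preserving diffeomorphism with the volume Lyapunov spectrum of $L$ is $C^\infty$ conjugate to $L$.
\end{defn}

\begin{thm}\label{thm:classification}
An ergodic automorphism $L$ of a nilmanifold $M$ is smoothly Lyapunov spectrum rigid if and only if $M$ is a torus and $L$ is irreducible.
\end{thm}

Thus the conjugacies of \cite{DeW21} on non-toral nilmanifolds are in general not $C^\infty$. Sufficiency in Theorem \ref{thm:classification} follows from Theorem \ref{thm:stability}, and necessity is Proposition \ref{prop:necessity}.

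Our method has a cost. The integer $r$ is large, and we make no attempt to optimize it. The non-hyperbolic theorem of \cite{GKS} needs closeness in $C^5$ or $C^{22}$, and the Anosov results quoted above need only $C^1$ closeness. We also do not settle the endpoint $\alpha=1/2$.

\subsection{Sketch of proof of Theorem \ref{thm:stability}}

We construct $h$ by a KAM iteration. Suppose that $f$ is $\eps$-close to $L$. The linearized conjugacy equation has an obstruction $\Omega(m)\in\mathbb C^d$ for each nonzero frequency $m$; these are familiar from \cite{Vee,DaK}. Our task is to bound $\Omega(m)$ by roughly $\eps^{1+\kappa}+\sqrt{\Delta(f)}$, for some $\kappa>0$. The idea of letting Lyapunov exponents control the obstructions in a KAM scheme is due to Dolgopyat and Krikorian \cite{DoK}, who used it for random perturbations of isometries; see also \cite{DeW24}.

On a Lyapunov subspace of $L$, the obstruction appears in the derivative cocycle as the rank one matrix $\Omega(m)\otimes m$. In Section \ref{sec:sums}, we bound the trace of this matrix by expanding sums of exponents to second order. The expansion is a version, with a uniform error term, of a formula of Ruelle \cite{Rue}. Up to a small error the matrix is then nilpotent, and it remains to rule out a nonzero nilpotent matrix.

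This is the main difficulty. Inside a Lyapunov subspace, such as the center, there is no dominated splitting and we have no expansion of the individual exponents. We use entropy instead. The invariance principle \cite{Led,AV,ASV} says that equal exponents force a measure on the projective bundle to be invariant under both stable and unstable holonomies. In Section \ref{sec:invariance}, we prove a version with an error of order $\sqrt{\Delta(f)}$ that does not require an invariant volume. (For stochastic differential equations, an estimate in the same spirit appears in \cite{BBP}.) In Section \ref{sec:obstructions}, we expand the two holonomies to first order. This yields a measure on the unit sphere of the Lyapunov subspace that is almost invariant under both $L$ and the flow of $\Omega(m)\otimes m$. Irreducibility shows that such a measure exists only if $\Omega(m)$ is small. At no point do we need to know whether $f$ is ergodic or accessible.

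\section{Preliminaries}

\subsection{Irreducible automorphisms}

Until Section \ref{sec:necessity}, $L$ is irreducible and ergodic. In particular, its eigenvalues are simple. Let $\lambda_1>\cdots>\lambda_p$ be their distinct moduli, and let $\R^d=E_1\oplus\cdots\oplus E_p$ be the corresponding splitting, with projections $P_i$. By Kronecker's theorem, the unstable and stable subspaces $E^u$ and $E^s$ are nonzero. We denote their projections by $P_u$ and $P_s$. Choose an inner product for which the $E_i$ are orthogonal and $L|_{E_i}=\lambda_iR_i$ with $R_i$ orthogonal.

Frequencies $m\in\Z^d$ are regarded as linear functionals. We scale the inner product so that $\abs m\ge1$ for $m\ne0$. We write $e_m(x)=e^{2\pi\ii mx}$, and $\widehat G(m)$ for the Fourier coefficients of a function $G$. The $C^s$ norm is $\|\cdot\|_s$.

Let $b=2\max\|L^{\pm1}\|$. Fix $\tau<1$ strictly larger than $\|L|_{E^s}\|$, $\|L^{-1}|_{E^u}\|$, and all ratios $\lambda_{i+1}/\lambda_i$. Fix $\theta\in(0,1)$ with $\tau^{1-\theta}b^\theta<1$, and an integer $k_0\ge 3d+4$ with $b\tau^{k_0}<1$. In Sections 2--5, the positive constants $c$, $C$, $\kappa$ and those implicit in $O(\cdot)$ depend only on $L$. They may change from line to line, and $\kappa\le 1$ is decreased finitely many times.

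\begin{lem}\label{lem:dioph}
Suppose that $m\in\Z^d$ is nonzero.
\begin{enumerate}
\item For $v\in E_i$, we have $\sum_{n=0}^{d-1}\abs{mR_i^nv}^2\ge c\abs m^{-2d}\abs v^2$. In particular, $\abs{mP_i}\ge c\abs m^{-d}$.
\item For $n\ge0$, both $\abs{mL^nP_u}$ and $\abs{mL^{-n}P_s}$ are at least $c\tau^{-n}\abs m^{-d}$.
\item Each of $E^s$ and $E^u$ contains a vector $w$ with $\abs w\le1$ and $\abs{e_m(w)-1}\ge c\abs m^{-d}$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a complex eigenbasis $v_1,\dots,v_d$ consisting of Galois conjugate vectors with algebraic integer entries. The numbers $mv_j$ are conjugate algebraic integers, and they are not all zero. So their product has modulus at least $1$, which gives $\abs{mv_j}\ge c\abs m^{-d}$. If $v=\sum c_jv_j\in E_i$, then $mR_i^nv=\sum c_j(mv_j)\omega_j^n$, where the $\omega_j$ are the distinct eigenvalues of $R_i$. The first item follows by inverting a Vandermonde matrix. The other two follow from the first.
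\end{proof}

\subsection{The obstructions}

We write a perturbation of $L$ as
\[
f(x)=L(x+X(x)),\qquad X\colon\T^d\to\R^d .
\]
Let $L^*u=L^{-1}u\circ L$. To first order, conjugating $f$ by $\Id+u$ replaces $X$ by $X+u-L^*u$. For $m\neq0$, define
\[
\Omega(m)=\Omega_X(m)=\sum_{n\in\Z}L^n\widehat X(mL^n).
\]
By Lemma \ref{lem:dioph}(2) and the choice of $k_0$, the series converges and
\begin{equation}\label{eq:trivial}
\abs{\Omega_X(m)}\le C\abs m^{dk_0}\|X\|_{k_0}.
\end{equation}
The following improvement of \eqref{eq:trivial} is the core of the paper.

\begin{prop}\label{prop:main}
There exist $\sigma,\kappa,C>0$ such that, if $\eps$ is sufficiently small and $\|X\|_{k_0}\le\eps$, then for all $m\ne0$,
\[
\abs{\Omega(m)}\le C\abs m^\sigma\left(\eps^{1+\kappa}+\sqrt{\Delta(f)}\,\log(1/\eps)\right).
\]
\end{prop}

From here to the end of Section \ref{sec:obstructions}, we assume that $\|X\|_{k_0}\le\eps$ and that $\eps$ is small. We will often use that the lifts to $\R^d$ satisfy $\|f^n-L^n\|_1\le C\eps b^{\abs n}$.

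\subsection{Invariant bundles and holonomies}

Each subspace $E$ of the form $E_1\oplus\cdots\oplus E_i$ or $E_i\oplus\cdots\oplus E_p$ continues to a $Df$-invariant bundle $E^f$. Its fiber at $x$ is the graph of a linear map $\gamma_E(x)\colon E\to E^\perp$, and $\|\gamma_E\|_\theta\le C\eps$. Indeed, the graph transform of $f$ or $f^{-1}$ contracts slopes by the factor $\tau$, and it preserves a ball of radius $C\eps$ in $C^\theta$ because $\tau b^\theta<1$. By taking intersections, we obtain the same for $E=E_i$.

Fix an index $i$. In the coordinate $P_i$, the restriction of $Df$ to $E_i^f$ is the cocycle
\[
A(x)=\lambda_iR_i(I+a(x)),\qquad a=P_i\,DX\,(I+\gamma_{E_i}).
\]
We have $\|a\|_\theta\le C\eps$ and $a=a_0+O(\eps^2)$, where $a_0=P_iDX|_{E_i}$. Write $A_n$ for the iterates of $A$, $n\in\Z$. Let $\Sp$ be the unit sphere of $E_i$, which may consist of two points. We give $\T^d\times\Sp$ the product of the standard probability measures, and set
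\[
F(x,v)=\left(f(x),\frac{A(x)v}{\abs{A(x)v}}\right).
\]
The Jacobian of $F^n$ with respect to this measure is
\[
\mc J_n(x,v)=\abs{\det D_xf^n}\,\abs{\det A_n(x)}\,\abs{A_n(x)v}^{-\dim E_i}.
\]

The continuation of $E^s$ is tangent to the strong stable foliation of $f$. In $\R^d$, the leaves of this foliation are graphs over $E^s$. For $w\in E^s$, let $S_wx$ be the point in the leaf of $x$ with $P_s(S_wx-x)=w$. This defines a continuous action of $E^s$ on $\T^d$, and $f^nS_wx=S_{w_n}f^nx$ for some $w_n\in E^s$ with $\abs{w_n}\le\tau^n\abs w$. Let $\jac_n$ be the Jacobian of $f^n$ along the leaves, in the coordinate $P_s$. Define
\[
H_w(x)=\lim_{n\to\infty}A_n(S_wx)^{-1}A_n(x),\qquad J_w(x)=\lim_{n\to\infty}\frac{\jac_n(S_wx)}{\jac_n(x)}.
\]
As $\|A_n\|\|A_n^{-1}\|\le e^{C\eps n}$, consecutive terms in either limit differ by $O(\eps\abs w^\theta(e^{C\eps}\tau^\theta)^n)$. So the limits are uniform, and for $w$ in a bounded set,
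\begin{equation}\label{eq:holonomy}
\|H_w-I\|+\abs{J_w-1}\le C\eps\abs w^\theta .
\end{equation}
Both $H_w$ and $J_w$ are cocycles over the action $S_w$. We lift the action by
\[
\tilde S_w(x,v)=\left(S_wx,\frac{H_w(x)v}{\abs{H_w(x)v}}\right).
\]
Then $F^n\tilde S_wz=\tilde S_{w_n}F^nz$. For $z'=\tilde S_wz$, put $\Theta(z,z')=\lim_{n\to\infty}\mc J_n(z)/\mc J_n(z')$. This limit is also uniform, and $\log\Theta$ is bounded when $w$ is bounded. For $w\in E^u$, we define $S_w$, $H_w$, $J_w$, $\tilde S_w$, and $\Theta$ in the same way, using the strong unstable foliation and letting $n\to-\infty$.

\begin{lem}\label{lem:jacobian}
For $w\in E^s\cup E^u$, the map $\tilde S_w$ is absolutely continuous, and its Jacobian at $z=(x,v)$ is $J_w(x)\,\Theta(z,\tilde S_wz)$.
\end{lem}

\begin{proof}
Suppose that $w\in E^s$; the other case is symmetric. We use the absolute continuity theorem for $C^2$ diffeomorphisms \cite[Ch.~7]{Pes}: the strong stable holonomy between smooth transversals $\Sigma$ and $\Sigma'$ is absolutely continuous, and if it sends $x$ to $y$, then its Jacobian at $x$ is $\lim\abs{\det Df^n|_{T_x\Sigma}}/\abs{\det Df^n|_{T_y\Sigma'}}$.

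The map $S_w$ is this holonomy from $x+(E^s)^\perp$ to $x+w+(E^s)^\perp$. The determinant of $D_xf^n$ on $(E^s)^\perp$ equals $\abs{\det D_xf^n}/\jac_n(x)$ times a continuous function of the image plane and of the stable space at $f^nx$. These last factors cancel in the limit. By Fubini's theorem, $S_w$ therefore has Jacobian $J_w(x)\lim\abs{\det D_xf^n}/\abs{\det D_{S_wx}f^n}$. The contribution of the sphere follows from the identity $A_n(S_wx)H_w(x)=H_{w_n}(f^nx)A_n(x)$, in which $H_{w_n}\to I$.
\end{proof}

We say that a function on $\T^d$ is \emph{of first order} if it differs by $O(\eps^{1+\kappa})$ from a function whose $C^\theta$ norm is $O(\eps)$. For $v\in E_i\otimes\mathbb C$, write $v\otimes m$ for the map $v'\mapsto(mv')v$ on $E_i$. Set
\[
B^-(m)=2\pi\ii\sum_{n\le0}P_iL^n\widehat X(mL^n)\otimes m,\qquad
B^+(m)=2\pi\ii\sum_{n\ge1}P_iL^n\widehat X(mL^n)\otimes m,
\]
so that $B^-(m)+B^+(m)=2\pi\ii\,P_i\Omega(m)\otimes m$.

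\begin{lem}\label{lem:first}
Suppose that $w\in E^s\cup E^u$ and $\abs w\le1$. Then $S_wx-x-w$, $J_w-1$, and $H_w-I$ are of first order. For $m\ne0$,
\[
\widehat{H_w}(m)=O(\eps^{1+\kappa})+
\begin{cases}
-(e_m(w)-1)\,B^-(m)&\text{if } w\in E^s,\\
\phantom{-}(e_m(w)-1)\,B^+(m)&\text{if } w\in E^u.
\end{cases}
\]
\end{lem}

\begin{proof}
Suppose that $w\in E^s$. We have
\begin{equation}\label{eq:S}
S_wx=x+w+\int_0^1\gamma_{E^s}(S_{tw}x)w\,dt.
\end{equation}
Replacing $S_{tw}x$ by $x+tw$ changes the integral by $O(\eps^{1+\theta})$, which proves the first claim.

Let $n$ be the largest integer with $b^n\le\eps^{-1/2}$. By \eqref{eq:holonomy}, $H_w(x)=A_n(S_wx)^{-1}A_n(x)+O(\eps\tau^{\theta n})$. Multiplying out,
\[
A_n(S_wx)^{-1}A_n(x)=I+\sum_{j=0}^{n-1}R_i^{-j}\left[a_0(f^jx)-a_0(f^jS_wx)\right]R_i^j+O(n^2\eps^2).
\]
We may replace $f^jx$ by $L^jx$, and $f^jS_wx$ by $L^j(x+w)$, at a total cost of $O(n\eps^{3/2})$. Hence
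\[
H_w(x)=I+\sum_{j\ge0}R_i^{-j}\left[a_0(L^jx)-a_0(L^j(x+w))\right]R_i^j+O(\eps^{1+\kappa}).
\]
The $j$th term has supremum $O(\eps\tau^j)$ and Lipschitz constant $O(\eps b^j)$. By the choice of $\theta$, the series has $C^\theta$ norm $O(\eps)$. The same argument applies to the scalar cocycle $1/\jac_n$, and handles $J_w$.

For $w\in E^u$, the argument is the same, and the series is
\[
\sum_{j\ge1}R_i^{j}\left[a_0(L^{-j}(x+w))-a_0(L^{-j}x)\right]R_i^{-j}.
\]
In both cases the Fourier coefficients are as stated, because $a_0\circ L^{-j}$ has coefficient $\widehat{a_0}(mL^j)$ at $m$, and $R_i^j\,\widehat{a_0}(mL^j)R_i^{-j}=2\pi\ii\,P_iL^j\widehat X(mL^j)\otimes m$ for all $j\in\Z$.
\end{proof}

\section{An invariance principle with an error term}\label{sec:invariance}

Fix $\Delta>\Delta(f)$, and a density $g$ for which the upper limit in \eqref{eq:Delta} is less than $\Delta$. Put
\[
\eta=\eps^{1+\kappa}+\sqrt\Delta\,\log(1/\eps).
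\]
We regard $g$ also as a probability measure on $\T^d\times\Sp$. Let $\tilde\mu$ be a weak limit point of $\frac1N\sum_{n=1}^NF^n_*g$. This measure is $F$-invariant. Let $\mu$ and $\nu$ be its marginals on $\T^d$ and $\Sp$.

Up to a bounded factor, the singular values of $Df^N$ are those of its restrictions to $E_1^f,\dots,E_p^f$, taken in this order. So for all large $N$, the integral of $\log(\|A_N\|\|A_N^{-1}\|)$ against $g$ is at most $2\Delta N+C$, and that of $\log\abs{\det Df^N}$ is at least $-d\Delta N$. Consequently,
\begin{equation}\label{eq:jac}
-\int\log\mc J_N\,g\le 3d\Delta N+C .
\end{equation}

\subsection{Holonomy invariance}

For a function $\varphi$ on $\T^d\times\Sp$, set
\[
\mc D_w\varphi=J_w\cdot\varphi\circ\tilde S_w-\varphi .
\]
The first part of the next proposition is the Pesin--Sinai construction of Gibbs $u$-states \cite{PS}. The exponents enter only in the second part.

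\begin{prop}\label{prop:invariance}
\begin{enumerate}
\item If $w\in E^u$ and $\varphi$ is continuous, then $\tilde\mu(\mc D_w\varphi)=0$.
\item If $w\in E^s$, $\abs w\le1$, and $\varphi$ is $C^1$, then $\abs{\tilde\mu(\mc D_w\varphi)}\le C\eta\|\varphi\|_1$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\rho$ be a positive continuous density on $\T^d\times\Sp$. The density of $F^n_*\rho$ is $\rho_n=(\rho\circ F^{-n})\,\mc J_{-n}$. By the definition of $\Theta$, the ratio $\rho_n(\tilde S_wz)\,\Theta(z,\tilde S_wz)/\rho_n(z)$ tends to $1$ uniformly. Changing variables with Lemma \ref{lem:jacobian}, we get $\int(\mc D_w\varphi)\rho_n\to0$. By approximation in $L^1$, the same holds for $\rho=g$.

(2) The idea is to add noise along the stable leaves. The noise does not change the exponents, but it dissipates entropy unless the measure is already invariant.

Let $p_{\pm1}=\frac14J_{\pm w}^{1/2}$ and $p_0=1-p_1-p_{-1}$. All three functions are at least $1/5$. Define a Markov chain on $\T^d\times\Sp$ as follows. The point $z_0$ has law $g$. Given $z_{n-1}$, set $y_n=Fz_{n-1}$, choose $\zeta_n\in\{-1,0,1\}$ with probability $p_{\zeta_n}(y_n)$, and set $z_n=\tilde S_{\zeta_nw}y_n$. By induction, $y_n$ and $z_n$ are both of the form $\tilde S_{w'}F^nz_0$ with $\abs{w'}\le(1-\tau)^{-1}$.

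\emph{Step 1: the entropy lost in one move.} Let $\rho_n$ and $\rho_n'$ be the densities of $y_n$ and $z_n$. They are bounded for each $n$. Define functions $\rho_{n,\zeta}$ by
\[
\rho_{n,\zeta}(\tilde S_{\zeta w}y)=\rho_n(y)/\Theta(y,\tilde S_{\zeta w}y).
\]
Thus $\rho_{n,0}=\rho_n$, and by Lemma \ref{lem:jacobian}, $\rho_{n,1}$ is the density of $(\tilde S_w)_*(J_w\rho_n)$. The cocycle identity gives $p_{-\zeta}\circ\tilde S_{\zeta w}=p_\zeta/J_{\zeta w}$. So, by the same lemma, the pair $(z_n,\zeta_n)$ has density $p_{-\zeta}(z)\rho_{n,\zeta}(z)$. Its relative entropy with respect to the probability density $p_{-\zeta}(z)\rho_n'(z)$ is
\begin{equation}\label{eq:In}
I_n=\Ex\left[\log\rho_n(y_n)-\log\Theta(y_n,z_n)-\log\rho_n'(z_n)\right].
\end{equation}
Pinsker's inequality gives $\|\rho_{n,\zeta}-\rho_n'\|_{L^1}\le C\sqrt{I_n}$ for each $\zeta$. Using $\zeta=0$ and $\zeta=1$, we obtain
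\begin{equation}\label{eq:pinsker}
\|\rho_{n+1}-F_*\rho_n\|_{L^1}\le C\sqrt{I_n},\qquad
\abs{\int(\mc D_w\varphi)\rho_n}\le C\sqrt{I_n}\,\|\varphi\|_0 .
\end{equation}

\emph{Step 2: the total loss.} We have $\rho_n(y_n)=\rho_{n-1}'(z_{n-1})/\mc J_1(z_{n-1})$, where $\rho_0'=g$. The definition of $\Theta$ gives
\[
\mc J_1(z_{n-1})\,\Theta(y_n,z_n)=\mc J_1(F^{n-1}z_0)\,\frac{\Theta(F^nz_0,z_n)}{\Theta(F^{n-1}z_0,z_{n-1})}.
\]
So the sum of the expressions \eqref{eq:In} telescopes:
\[
\sum_{n=1}^NI_n=\int g\log g-\int\rho_N'\log\rho_N'-\Ex\log\mc J_N(z_0)-\Ex\log\Theta(F^Nz_0,z_N).
\]
The integral $\int\rho_N'\log\rho_N'$ is nonnegative, and the last term is bounded. By \eqref{eq:jac},
\begin{equation}\label{eq:total}
\limsup_{N\to\infty}\frac1N\sum_{n=1}^NI_n\le3d\Delta .
\end{equation}

\emph{Step 3: removing the noise.} Let $K\ge1$. By \eqref{eq:pinsker},
\[
\abs{\Ex\,\mc D_w\varphi(F^Ky_n)}\le C\|\varphi\|_0\sum_{j=n}^{n+K}\sqrt{I_j}.
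\]
Now $F^Ky_n=\tilde S_{w'}F^{n+K}z_0$ with $\abs{w'}\le C\tau^K$. The map $\tilde S_{w'}$ commutes with $\tilde S_w$, and $(J_w\circ S_{w'})\,J_{w'}=(J_{w'}\circ S_w)\,J_w$. So \eqref{eq:holonomy} shows that $\mc D_w\varphi$ changes by at most $C\abs{w'}^\theta\|\varphi\|_1$ under $\tilde S_{w'}$. Therefore
\[
\abs{\Ex\,\mc D_w\varphi(F^{n+K}z_0)}\le C\|\varphi\|_1\Big(\tau^{\theta K}+\sum_{j=n}^{n+K}\sqrt{I_j}\Big).
\]
Average over $n$, and apply the Cauchy--Schwarz inequality and \eqref{eq:total}. As $\mc D_w\varphi$ is continuous, we find that $\abs{\tilde\mu(\mc D_w\varphi)}\le C(\tau^{\theta K}+K\sqrt\Delta)\|\varphi\|_1$. Finally, take the least $K$ with $\tau^{\theta K}\le\eps^2$.
\end{proof}

\subsection{Equidistribution}

The next two lemmas use only the first part of Proposition \ref{prop:invariance}.

\begin{lem}\label{lem:product}
For $m\ne0$ and $\psi\in C^1(\Sp)$, we have $\abs{\tilde\mu(e_m\psi)}\le C\eps\abs m^{d+1}\|\psi\|_1$. For $G\in C^\theta(\T^d)$,
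\[
\abs{\tilde\mu(G\psi)-\nu(\psi)\int G\,dx}\le C\eps^\kappa\|G\|_\theta\|\psi\|_1 .
\]
\end{lem}

\begin{proof}
Take $w\in E^u$ as in Lemma \ref{lem:dioph}(3). By \eqref{eq:holonomy} and \eqref{eq:S},
\[
\mc D_w(e_m\psi)=(e_m(w)-1)\,e_m\psi+O(\eps\abs m\|\psi\|_1).
\]
The left side has integral zero, which gives the first claim. Now replace $G$ by its Fej\'er mean of order $T$. This bounds the difference in the second claim by $C(T^{-\theta}+\eps T^{2d+1})\|G\|_\theta\|\psi\|_1$. Take $T$ comparable to $\eps^{-1/(2d+2)}$.
\end{proof}

\begin{lem}\label{lem:decay}
For $m\ne0$ and $n\ge0$, we have $\abs{\mu(e_{mL^n})}\le C\eps\abs m^{2d+2}(\tau^{\theta n}+\eps)$.
\end{lem}

\begin{proof}
Let $m'=mL^n$. Then $\abs{m'}\le\abs{m'P_u}+\abs m$ and $\abs{m'P_u}\ge c\tau^{-n}\abs m^{-d}$. If $\abs{m'P_u}<1$, then $\abs{m'}\le2\abs m$ and $1\le C\tau^{\theta n}\abs m^d$, so the claim follows from Lemma \ref{lem:product}.

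Otherwise, choose $w\in E^u$ with $m'w=1/2$ and $\abs w=1/(2\abs{m'P_u})$. Let $Q=\abs{m'}\abs w$, so that $1/2\le Q\le C\abs m^{d+1}$. It suffices to prove that $\mu(e_{m'})=O(\eps Q\abs w^\theta+\eps^2Q^2)$, and we may assume that $\eps Q\le1$. Let $G(x)=m'\gamma_{E^u}(x)w$. Then $\|G\|_\theta\le C\eps Q$. By \eqref{eq:holonomy} and the unstable version of \eqref{eq:S},
\[
J_w\cdot e_{m'}\circ S_w=-e_{m'}(1+2\pi\ii G)+O(\eps Q\abs w^\theta+\eps^2Q^2),\qquad
G\circ S_w=G+O(\eps Q\abs w^\theta).
\]
Hence $\varphi=e_{m'}(1-\pi\ii G)$ satisfies $\mc D_w\varphi=-2e_{m'}+O(\eps Q\abs w^\theta+\eps^2Q^2)$. Integrate against $\mu$.
\end{proof}

\section{Sums of exponents to second order}\label{sec:sums}

Let $E=E_1\oplus\cdots\oplus E_l$ for some $1\le l\le p$, and let $P$ be the projection to $E$. For a linear map $\Gamma\colon E\to E^\perp$, set
\[
\Phi(x,\Gamma)=\log\det\big(I+P\,D_xX\,(I+\Gamma)\big),\qquad \phi(x)=\Phi(x,\gamma_E(x)).
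\]
Thus $\phi+\log\abs{\det L|_E}$ is the logarithmic Jacobian of $Df$ on $E^f$, in the coordinate $P$. This Jacobian for $Df^N$ agrees, up to a bounded factor, with the product of the $\dim E$ largest singular values of $Df^N$. So the definition of $\mu$ gives
\begin{equation}\label{eq:sum}
\abs{\mu(\phi)}\le d\Delta .
\end{equation}
Note that $mP\Omega(m)$ is constant along each orbit $\{mL^n:n\in\Z\}$.

\begin{prop}\label{prop:ruelle}
With one $m$ chosen from each nonzero orbit,
\[
\mu(\phi)=-2\pi^2\sum_m\abs{mP\Omega(m)}^2+O(\eps^{2+\kappa}).
\]
The sum on the right is $O(\eps^2)$.
\end{prop}

\begin{proof}
Write $\phi=t+q$, where $t=\tr(P\,DX|_E)$ and $\|q\|_\theta\le C\eps^2$. Let $\kappa_1$ be the exponent in Lemma \ref{lem:product}. Let $n$ be the largest integer with $b^{4n}\le\eps^{-\kappa_1/2}$, so that $\tau^{\theta n}$ is at most a constant times a positive power of $\eps$.

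\emph{Step 1: comparison of $\mu$ with the images of volume.} We claim that for $n\le j\le2n$,
\begin{equation}\label{eq:response}
\int\phi\circ f^j\,dx=\mu(\phi)+O(\eps^{2+\kappa}).
\end{equation}
Both $\mu(q)$ and $\int q\circ f^j\,dx$ equal $\int q\,dx+O(\eps^{2+\kappa})$. For the first this is Lemma \ref{lem:product}, and for the second it holds because $\abs{\det Df^j}=1+O(j\eps)$. To treat $t$, let $\mu'$ be $\mu$ minus Lebesgue measure. As $\mu$ is invariant,
\[
\mu(t)-\int t\circ f^j\,dx=\mu'(t\circ f^j-t\circ L^j)+\sum_{m\ne0}\widehat t(m)\,\mu(e_{mL^j}).
\]
We have $\|t\circ f^j-t\circ L^j\|_1\le C\eps^2b^{2j}$, so the first term is $O(\eps^{2+\kappa_1/2})$ by Lemma \ref{lem:product}. The sum is $O(\eps^2(\tau^{\theta j}+\eps))$ by Lemma \ref{lem:decay}, since $\abs{\widehat t(m)}\le C\eps\abs m^{-3d-3}$. This proves \eqref{eq:response}.

\emph{Step 2: a minor with mean one.} Let $Y_j(x)=\det(L^{-j}P\,D_xf^j|_E)$. The map $L^{-j}Pf^j$ differs from $P$ by a periodic function. So $(Y_j-1)\,dx$ is an exact form, and $\int Y_j\,dx=1$.

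The plane $D_xf^j(E)$ is the graph of a map $\Gamma_j$ with $\abs{\Gamma_j-\gamma_E(f^jx)}\le C\eps\tau^j$. Hence
\[
\log Y_{j+1}-\log Y_j=\Phi(f^jx,\Gamma_j)=\phi(f^jx)+O(\eps^2\tau^j).
\]
Together with \eqref{eq:response}, this gives
\begin{equation}\label{eq:increment}
\int\log Y_{2n}\,dx-\int\log Y_n\,dx=n\big(\mu(\phi)+O(\eps^{2+\kappa})\big).
\end{equation}
For $j\le2n$, it also gives $\log Y_j=t_j+O(\eps^2b^j)$, where $t_j=t+t\circ L+\cdots+t\circ L^{j-1}=O(j\eps)$. Expanding the exponential in $\int e^{\log Y_j}dx=1$, we get
\begin{equation}\label{eq:jensen}
\int\log Y_j\,dx=-\frac12\int(\log Y_j)^2dx+O(j^3\eps^3)=-\frac12\int t_j^2\,dx+O(\eps^{2+\kappa}).
\end{equation}

\emph{Step 3: the variance.} The function $t$ has mean zero. By Lemma \ref{lem:dioph}(2), its correlations $c_j=\int t\cdot t\circ L^j\,dx$ are $O(\eps^2\tau^{\abs j})$. Let $V=\sum_{j\in\Z}c_j$. Then $V=O(\eps^2)$ and $\int t_{2n}^2-\int t_n^2=n(V+O(\eps^2\tau^n))$. Comparing \eqref{eq:increment} with \eqref{eq:jensen}, we conclude that $\mu(\phi)=-V/2+O(\eps^{2+\kappa})$. Finally, $\widehat t(m)=2\pi\ii\,mP\widehat X(m)$, so Parseval's identity gives
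\[
V=\sum_m\Big|\sum_{j\in\Z}\widehat t(mL^j)\Big|^2=4\pi^2\sum_m\abs{mP\Omega(m)}^2,
\]
with one $m$ from each nonzero orbit.
\end{proof}

Combining the proposition with \eqref{eq:sum}, and taking the difference of two consecutive values of $l$, we obtain the bound on the traces.

\begin{cor}\label{cor:trace}
For all $m\ne0$, we have $\abs{mP_i\Omega(m)}\le C\eta$.
\end{cor}

\section{Bounding the obstructions}\label{sec:obstructions}

We extend each function $\psi$ on $\Sp$ to $E_i\setminus\{0\}$ so that it is homogeneous of degree zero. For a linear map $B$ of $E_i$, let $\partial_B\psi(v)=D_v\psi(Bv)$. We extend this notation to complex $B$ by linearity.

\begin{lem}\label{lem:flow}
Suppose that $m\ne0$, and let $B=P_i\Omega(m)\otimes m$. For every $\psi\in C^2(\Sp)$,
\[
\abs{\nu(\partial_B\psi)}\le C\abs m^{d+2}\eta\,\|\psi\|_2 .
\]
\end{lem}

\begin{proof}
We may assume that $\nu(\psi)=0$ and $\|\psi\|_2\le1$. Let $\varphi=e_{-m}\psi$. For $w\in E^s\cup E^u$ with $\abs w\le1$, Taylor's formula gives
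\[
J_w\cdot\varphi\circ\tilde S_w=e_{-m}(w)\,e_{-m}(x)\left[\psi+G(x)\psi+\partial_{H_w(x)-I}\psi\right]+O(\abs m^2\eps^2),
\]
where $G(x)=J_w(x)-1-2\pi\ii\,m(S_wx-x-w)$. We integrate against $\tilde\mu$, using Lemmas \ref{lem:first} and \ref{lem:product}. The term containing $G$ contributes $O(\abs m^2\eps^{1+\kappa})$, because $\nu(\psi)=0$. In the last term of the bracket, we apply Lemma \ref{lem:product} to each matrix entry, and $H_w-I$ gets replaced by $\widehat{H_w}(m)$ with the same error. By Proposition \ref{prop:invariance}, the left side has integral $\tilde\mu(\varphi)+O(\abs m\eta)$. Therefore
\[
(e_m(w)-1)\,\tilde\mu(\varphi)=\nu\big(\partial_{\widehat{H_w}(m)}\psi\big)+O(\abs m^2\eta).
\]
Apply this to the two vectors given by Lemma \ref{lem:dioph}(3), and insert the formulas of Lemma \ref{lem:first}. We find that both $-\nu(\partial_{B^-(m)}\psi)$ and $\nu(\partial_{B^+(m)}\psi)$ equal $\tilde\mu(\varphi)+O(\abs m^{d+2}\eta)$. Their difference is $2\pi\ii\,\nu(\partial_B\psi)$.
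\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Fix a small constant $c_1$. If $\eps>c_1\abs m^{-2d-2}$, then \eqref{eq:trivial} gives $\abs{\Omega(m)}\le C\abs m^{dk_0+2d+2}\eps^2$, and we are done. So assume that $\eps\le c_1\abs m^{-2d-2}$.

Let $\omega$ be the real or the imaginary part of $P_i\Omega(m)$, and let $\xi=m|_{E_i}$. Recall that $\abs\xi\ge c\abs m^{-d}$. Let $\omega'$ be the orthogonal projection of $\omega$ to $\ker\xi$. Corollary \ref{cor:trace} says that $\abs{\omega-\omega'}\abs\xi\le C\eta$. So it remains to bound $\omega'$, which we may assume is nonzero. By Lemma \ref{lem:flow}, for real $\psi$,
\begin{equation}\label{eq:nilpotent}
\abs{\nu(\partial_{\omega'\otimes m}\psi)}\le C\abs m^{d+2}\eta\,\|\psi\|_2 .
\end{equation}
The functions $y(v)=\langle\omega',v\rangle/\abs{\omega'}$ and $z(v)=\xi(v)/\abs\xi$ are part of an orthonormal coordinate system on $E_i$. In these coordinates, $\partial_{\omega'\otimes m}=\abs{\omega'}\abs\xi\,z\,\partial_y$.

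First we show that $\nu$ does not concentrate on the hyperplane $z=0$. As $\tilde\mu$ is $F$-invariant, $\nu(z^2\circ R_i^n)=\nu(z^2)+O(\eps)$ for $0\le n<d$. Summing over $n$ and using Lemma \ref{lem:dioph}(1), we get $\nu(z^2)\ge c\abs m^{-2d-2}-C\eps$. If $c_1$ is small enough, then
\[
\nu(z^4)\ge\nu(z^2)^2\ge4\delta,\qquad\text{where }\delta=c\abs m^{-4d-4}\le1 .
\]

Next we test \eqref{eq:nilpotent} on the function
\[
\psi(v)=\frac{yz}{\abs v\,(z^2+\delta^2\abs v^2)^{1/2}},
\]
which satisfies $\|\psi\|_2\le C\delta^{-2}$. On the unit sphere, $1-y^2\ge z^2$, and so
\[
z\,\partial_y\psi=\frac{z^2(1-y^2)}{(z^2+\delta^2)^{1/2}}-\frac{\delta^2y^2z^2}{(z^2+\delta^2)^{3/2}}\ge\frac{z^4}{2}-\delta .
\]
Thus $\nu(z\,\partial_y\psi)\ge\delta$, and \eqref{eq:nilpotent} yields $\abs{\omega'}\abs\xi\le C\delta^{-3}\abs m^{d+2}\eta$.

We have shown that $\abs{P_i\Omega(m)}\le C\abs m^\sigma\eta$ for some $\sigma$ depending only on $L$. The index $i$ was arbitrary. Letting $\Delta$ decrease to $\Delta(f)$ finishes the proof.
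\end{proof}

\section{Proof of the main theorem}

From now on, $\kappa$ is the exponent in Proposition \ref{prop:main}, and $\eta=\eps^{1+\kappa}+\sqrt{\Delta(f)}\log(1/\eps)$. We use two standard facts about $C^s$ norms; see \cite{Ham}. The first is the interpolation inequality $\|X\|_s\le C_r\|X\|_0^{1-s/r}\|X\|_r^{s/r}$ for $s\le r$. The second is that, among diffeomorphisms that are bounded in $C^1$ together with their inverses, the $C^s$ norm of a composition or an inverse is at most $C_s$ times one plus the sum of the $C^s$ norms of the maps involved.

\begin{lem}\label{lem:step}
There exists $\sigma_1$ with the following property. Suppose that $\|X\|_{k_0}\le\eps$, that $T\ge1$, and that $T^{\sigma_1}\eps$ is sufficiently small. Then there is a trigonometric polynomial $u$ such that $h=\Id+u$ is a diffeomorphism and $h^{-1}\circ f\circ h=L(\Id+X')$, where for all integers $s\ge1$ and $r>k_0+d$,
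\begin{gather*}
\|u\|_s\le C_sT^{\sigma_1}\|X\|_s,\qquad 1+\|X'\|_s\le C_sT^{\sigma_1}(1+\|X\|_s),\\
\|X'\|_0\le CT^{\sigma_1}\eta+C_rT^{\sigma_1-r}\|X\|_r .
\end{gather*}
\end{lem}

\begin{proof}
Let $X_T$ be the part of the Fourier series of $X$ with $\abs m\le T$. In each nonzero orbit of frequencies, choose an element $m_0$ of least norm.

Suppose that $0<\abs m\le T$, and write $m=m_0L^n$. Lemma \ref{lem:dioph}(2) gives $\tau^{-\abs n}\le CT^{d+1}$, so $b^{\abs n}\le CT^C$. We have
\[
\widehat X(m)e_m=(L^*)^n\big(L^n\widehat X(m)\,e_{m_0}\big).
\]
By telescoping, the difference $\widehat X(m)e_m-L^n\widehat X(m)e_{m_0}$ equals $L^*u_m-u_m$, where $u_m$ is a sum of $\abs n$ Fourier modes. Their coefficients are at most $b^{\abs n}|\widehat X(m)|$. Their frequencies $m_0L^j$ have norm at most $\abs m$, because $j\mapsto\abs{m_0L^j}^2$ is convex. The constant term $\widehat X(0)$ is also of the form $L^*u_0-u_0$, as $1$ is not an eigenvalue of $L$. Summing over $m$ and taking real parts, we obtain
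\[
X_T=L^*u-u+Y,\qquad Y=\operatorname{Re}\sum_{\abs{m_0}\le T}\Omega_{X_T}(m_0)\,e_{m_0},\qquad\|u\|_s\le C_sT^C\|X\|_s .
\]
In particular, $\|u\|_1$ is small if $\sigma_1$ is large. So $h$ is a diffeomorphism, and the bound on $\|X'\|_s$ follows from the estimate for compositions.

We have $\Omega_{X_T}=\Omega_X-\Omega_{X-X_T}$ and $\|X-X_T\|_{k_0}\le C_rT^{k_0+d-r}\|X\|_r$. Proposition \ref{prop:main} and \eqref{eq:trivial} give
\[
\|Y\|_0\le CT^C\eta+C_rT^{C-r}\|X\|_r .
\]
Finally, with $f'=h^{-1}\circ f\circ h$, the equation $h\circ f'=f\circ h$ reads $X'=u+X\circ h-L^{-1}u\circ f'$. Hence
\[
X'=X-X_T+Y+O\big(\|X\|_1\|u\|_0+\|u\|_1\|X'\|_0\big).
\]
The term $\|u\|_1\|X'\|_0$ is absorbed by the left side, and $\|X\|_1\|u\|_0\le CT^C\eps^2$. This proves the last estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stability}]
Let $k'=\max(k+1,k_0)$. Choose $0<\beta\le\kappa/4$ with $\alpha\le1/(2+8\beta)$. Then choose $r>k'+d$ so large that
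\[
\frac{\beta(r-\sigma_1)}{2\sigma_1}\ge4,\qquad(1+3\beta)\Big(1-\frac{k'}r\Big)-(1+\beta)\frac{k'}r\ge1+2\beta .
\]
Suppose that $\eps_0=\|X\|_r$ is small and nonzero, and set $\eps_{n+1}=\eps_n^{1+\beta}$. Starting from $f_0=f$, we construct conjugates $f_n=L(\Id+X_n)$ of $f$ with
\begin{equation}\label{eq:induction}
\|X_n\|_{k'}\le\eps_n,\qquad 1+\|X_n\|_r\le\eps_n^{-1}.
\end{equation}
All of them satisfy $\Delta(f_n)=\Delta(f)$.

If $\sqrt{\Delta(f)}>\eps_n^{1+4\beta}$, then we stop. In that case $\|X_n\|_k\le\eps_n\le\Delta(f)^\alpha$, as required. Otherwise we apply Lemma \ref{lem:step} to $f_n$, with $\eps=\eps_n$ and $T^{\sigma_1}=\eps_n^{-\beta/2}$, and obtain $u_n$ and $f_{n+1}$. Here $\eta\le2\eps_n^{1+4\beta}\log(1/\eps_n)$. So, for $\eps_0$ small,
\[
\|X_{n+1}\|_0\le\eps_n^{1+3\beta},\qquad 1+\|X_{n+1}\|_r\le C_r\eps_n^{-1-\beta/2}\le\eps_{n+1}^{-1}.
\]
Interpolation gives $\|X_{n+1}\|_{k'}\le C_r\eps_n^{1+2\beta}\le\eps_{n+1}$, which completes the induction step.

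We have $\|u_n\|_{k'}\le C\eps_n^{1-\beta/2}$. Hence the diffeomorphisms $h_n=(\Id+u_0)\circ\cdots\circ(\Id+u_{n-1})$, which satisfy $f_n=h_n^{-1}\circ f\circ h_n$, remain within $C\eps_0^{1/2}$ of the identity in $C^{k'}$. If $\Delta(f)>0$, then the process stops at some $n$, and we take $h=h_n$. If $\Delta(f)=0$, then it never stops, and $h_n$ converges in $C^k$ to a diffeomorphism $h$ with $h^{-1}\circ f\circ h=L$.

It remains to see that in the second case $h$ is $C^\infty$ when $f$ is. For each $s$, Lemma \ref{lem:step} gives
\[
1+\|X_n\|_s\le C_s^n(\eps_0\cdots\eps_{n-1})^{-\beta/2}(1+\|X\|_s)\le C_s^n\eps_n^{-1/2}(1+\|X\|_s)\le C_{s,f}\,\eps_n^{-1}.
\]
Interpolating between $C^0$ and $C^{4s}$, we get $\|X_n\|_s\le C_{s,f}\,\eps_n^{1/2}$, and thus $\|u_n\|_s\le C_{s,f}\,\eps_n^{1/4}$. These bounds are summable, so $h_n$ converges in every $C^s$.
\end{proof}

\section{Necessity of irreducibility}\label{sec:necessity}

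The perturbations used here are shears of the kind introduced by de la Llave \cite{Lla} and developed in \cite{Gog,DeW21}. We check that they do not need hyperbolicity.

\begin{prop}\label{prop:necessity}
Suppose that $L$ is an ergodic automorphism of a nilmanifold $M=N/\Gamma$, and that either $N$ is not abelian or $L$ is a reducible toral automorphism. Then there are arbitrarily $C^\infty$-small volume-preserving perturbations of $L$ that have the volume Lyapunov spectrum of $L$ and are not $C^\infty$ conjugate to $L$.
\end{prop}

\begin{proof}
Let $\mf n$ be the Lie algebra of $N$. If $N$ is abelian, let $\mf t$ be a proper nonzero invariant rational subspace, and let $\bar M$ be the quotient torus. Otherwise, let $\mf t$ be the last nonzero term of the lower central series, and let $\bar M$ be the torus $N/[N,N]\Gamma$. In both cases $\mf t$ is central, it is killed by the projection $x\mapsto\bar x$ to $\bar M$, and the induced automorphism $\bar L$ is ergodic. As $\abs{\det L|_{\mf t}}=1$, we may pick a nonzero $v_0\in\mf t$ in the sum of the generalized eigenspaces whose eigenvalues have modulus at least $1$. Pick a nonzero frequency $m$ of $\bar M$, which we also view as a functional on $\mf n$. For small $t\ne0$, define
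\[
f(x)=L\big(\exp(t\sin(2\pi m\bar x)\,v_0)\,x\big).
\]
In a right-invariant frame,
\[
D_xf^n=L^n\Big(I+\sum_{j=0}^{n-1}c_j(x)\,L^{-j}v_0\otimes mL^j\Big),\qquad c_j(x)=2\pi t\cos(2\pi m\bar L^j\bar x).
\]
So $Df$ acts as $L$ on both $\mf t$ and $\mf n/\mf t$. It follows that $f$ preserves volume and has the volume spectrum of $L$.

On the stable subspace $\mf n^s$, the series $W(x)=\sum_{j\ge0}c_j(x)\,L^{-j}v_0\otimes mL^j$ converges. The formula for $Df^n$ shows that the vectors $v-W(x)v$, $v\in\mf n^s$, are contracted exponentially. If $f$ were $C^\infty$ conjugate to $L$, then these vectors would form the image of the stable bundle of $L$, and $W$ would be a $C^\infty$ function on $\bar M$.

The functional $m$ vanishes on neither the stable nor the unstable subspace of $\bar L$. Otherwise, all eigenvalues of $\bar L$ on the rational span of the $mL^j$ would have modulus one, and Kronecker's theorem would contradict ergodicity. So the frequencies $\pm mL^j$ are distinct and grow exponentially as $j\to\infty$. The Fourier coefficient of $W$ at $mL^j$ is $\pi t\,L^{-j}v_0\otimes mL^j|_{\mf n^s}$, which is nonzero and decays at most exponentially in $j$. Hence $W$ is not $C^\infty$.
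\end{proof}

This completes the proof of Theorem \ref{thm:classification}.

\section{Examples}\label{sec:examples}

\subsection{Automorphisms with a large center}

Lehmer's polynomial $x^{10}+x^9-x^7-x^6-x^5-x^4-x^3+x+1$ is irreducible, and exactly eight of its roots lie on the unit circle. Its companion matrix is an ergodic automorphism of $\T^{10}$ with eight-dimensional center, and it is rigid by Theorem \ref{thm:rigidity}. The same holds for the minimal polynomial of any Salem number.

Now let $L$ be any irreducible ergodic automorphism with nonzero center $E^c$. Consider a smooth, $C^r$-small, volume-preserving perturbation for which $X$ takes values in $E^c$. Then $Df$ preserves $E^c$ and acts as $L$ on the quotient, so only the center exponents can change. Theorem \ref{thm:rigidity} gives a dichotomy: either $f$ is $C^\infty$ conjugate to $L$, or at almost every point $f$ has both a positive and a negative center exponent.

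Proposition \ref{prop:main} makes the second case explicit. Take $X=t\sin(2\pi mx)\,v$ with $m\ne0$ and $0\ne v\in E^c\cap\ker m$. Then $\abs{\Omega(m)}=t\abs v/2$. So for small $t>0$, at almost every point some center exponent has absolute value at least $ct^2/\log^2(1/t)$, where $c>0$ depends on $L$, $m$, and $v$.

\subsection{The exponent \texorpdfstring{$1/2$}{1/2}}

Suppose that each $E_i$ is one-dimensional, as is the case on $\T^2$. Proposition \ref{prop:ruelle} uses nothing about the density $g$ except that it is bounded. Applied to $g=1$ and to every limit point $\mu$, it gives $\Delta(f)\le C\|X\|_{k_0}^2$.

Choose a smooth $X$ with $X(0)=0$ and $D_0X=I$, and let $f_t=L(\Id+tX)$. Then $\Delta(f_t)\le Ct^2$. On the other hand, every $C^1$ conjugate of $f_t$ has a fixed point at which the Jacobian is $(1+t)^d$, and so lies at $C^1$ distance at least $c\abs t$ from $L$. Hence Theorem \ref{thm:stability} fails for every $\alpha>1/2$.

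\end{document}
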